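\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\sS}{\mathbb{S}}
\newcommand{\SA}{\mathcal{A}}
\newcommand{\SM}{\mathcal{M}}
\newcommand{\SN}{\mathcal{N}}
\newcommand{\rk}{\operatorname{rk}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{One smooth manifold caps all contact $5$--spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed $6$--manifold $Y$ such that, for every compact simply connected spin $6$--manifold $W$, the sum $W\#Y$ is a symplectic cap for every contact structure on $\partial W$, tight or overtwisted, in the almost contact class given by the spin structure.
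\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{symplectic cap} for a closed cooriented contact manifold $(M,\xi)$ is a compact symplectic manifold $W$ with concave boundary $(M,\xi)$. A cap carries an almost complex structure which induces the almost contact class of $\xi$. The existence problem asks which almost complex manifolds $W$ are caps for a given $\xi$. When $(M,\xi)$ is the standard sphere, this is the existence problem for symplectic structures on closed manifolds.\\

\noindent The corresponding problem for contact structures is solved. Casals, Pancholi and Presas \cite{CPP} showed that almost contact $5$--manifolds are contact, and Borman, Eliashberg and Murphy \cite{BEM} treated all dimensions by means of overtwisted structures. On the symplectic side there are obstructions in dimension $4$ \cite{Ta}. In higher dimensions only the formal obstructions are known, and an $h$--principle is not excluded \cite{El}. Eliashberg and Murphy \cite{EM} proved an $h$--principle for exact cobordisms, but it requires the concave end to be overtwisted. Such an end cannot be filled, so their cobordisms do not close up.\\

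\noindent Every contact manifold has some cap. This is due to Lisca and Mati\'c \cite{LM} in the Stein fillable case, to Etnyre and Honda \cite{EH} in dimension $3$, and to Conway and Etnyre \cite{CoE} and Lazarev \cite{La} in general. These constructions give no control on the topology of the cap. Lazarev points out in \cite{La} that contact structures in a single almost contact class might require caps of very different topology. We show that in dimension $5$, for $c_1=0$, they do not. In fact the topology of a simply connected spin cap can be prescribed up to one universal summand.\\

\noindent Let $Y$ be the closed simply connected spin $6$--manifold with $H^2(Y)=\Z^4$, $H^3(Y)=0$ and
\begin{equation}\label{eq:Y}
x^3=6x_3(x_1^2+x_1x_2-x_2^2)+6x_1^3,\qquad p_1(Y)\,x=24x_4 .
\end{equation}
It exists and is unique by Wall's classification. Recall also that a spin structure on a $6$--manifold determines a homotopy class of almost complex structures with $c_1=0$, and hence an almost contact class on the boundary.

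\begin{theorem}\label{main}
Let $W$ be a compact simply connected spin $6$--manifold. Let $\xi$ be any contact structure on $\partial W$, oriented as a concave boundary, in the almost contact class given by the spin structure. Then $W\#Y$ admits a symplectic form with concave boundary $(\partial W,\xi)$.
\end{theorem}

\noindent The boundary may be empty or disconnected, and it may have any fundamental group. The homology of $W$ may have torsion. Some summand is necessary, since a cap has a class with positive cube in $H^2(W,\partial W;\R)$.

\begin{corollary}\label{cor:common}
Given a closed $5$--manifold and an almost contact class on it with $c_1=0$, there is one smooth manifold which is a cap for all contact structures in that class. For $\sS^5$ it can be taken to be the complement of a ball in $Y$.
\end{corollary}

\noindent Since $\xi$ is allowed to be fillable, the theorem produces closed manifolds.

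\begin{corollary}\label{cor:closed}
Let $X$ be a closed connected oriented $6$--manifold.
\begin{enumerate}
\item[a.] Any symplectic form with convex boundary on the complement of an open ball in $X$ extends to $X\#Y$. In particular, every Liouville structure on the $6$--ball embeds symplectically in $Y$, for some symplectic form on $Y$.
\item[b.] If $X$ is simply connected and spin, then $X\#Y$ is symplectic.
\end{enumerate}
\end{corollary}

\begin{remark}
Part a.\ assumes nothing on $\pi_1(X)$ or $w_2(X)$. Up to the summand $Y$, it reduces the closed existence problem in dimension $6$ to a problem in which the contact boundary is free. We do not solve the closed problem itself: the summand is not removed, and neither the symplectic class nor the Chern class on it is prescribed.
\end{remark}

\noindent The proof draws on three groups of ideas:
\begin{itemize}
\item[-] Lazarev's maximal contact structures \cite{La} and the Giroux correspondence of Breen, Honda and Huang \cite{BHH,HH}. They reduce the theorem to embedding a Weinstein Lefschetz fibration in a given closed smooth manifold.
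\item[-] The monodromy theorems of Ebeling and Beauville \cite{Eb,Be} and of Portilla Cuadrado and Salter \cite{PS}. They supply many spheres in a projective surface $F$ of large degree.
\item[-] Gompf's sum \cite{Go} and the wall crossing of Guillemin and Sternberg \cite{GS}. We sum along $F$ many blow--ups of $\CP^3$, modelled on the building blocks of twisted connected sums \cite{Ko,CHNP}. The base curve of the pencil is replaced by spheres, which removes third homology as in the conifold transitions of \cite{STY}.
\end{itemize}
The main point is that these spheres are placed at different levels of a moment map. They need not be holomorphic for a common complex structure, so their classes can be chosen almost freely. This freedom controls the diffeomorphism type of the sum, however large $F$ is.\\

\noindent The steps of the argument are distributed as follows:
\begin{itemize}
\item[-] Section \ref{sec:prelim} states the main results taken from the literature.
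\item[-] In Section \ref{sec:fibre} we find a suitable Lefschetz fibration and embed its fibre in $F$.
\item[-] In Section \ref{sec:legs} we associate to certain sequences of classes in $F$, called chains, a symplectic manifold with boundary $F\times\sS^1$, called a leg. A leg can carry one Lefschetz thimble.
\item[-] In Section \ref{sec:chains} we construct chains with prescribed characteristic numbers.
\item[-] In Section \ref{sec:end} the legs are glued and Theorem \ref{main} is deduced.
\end{itemize}
Section \ref{sec:chains} is purely arithmetic. It uses only Section \ref{sec:prelim} and the definitions and formulas at the beginning of Section \ref{sec:legs}.

\section{Preliminaries.}\label{sec:prelim}

\subsection{Spin $6$--manifolds}
For a finitely generated free abelian group $L$, let $\SA(L)$ be the group of pairs $(\mu,p)$, with $\mu$ a symmetric trilinear form and $p$ a linear form on $L$, such that
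$$\mu(x,x,y)\equiv\mu(x,y,y)\bmod 2,\qquad p(x)\equiv4\mu(x,x,x)\bmod 24 .$$
We often identify $\mu$ with the polynomial $\mu(x,x,x)$.

\begin{theorem}[\cite{Wa}, see also \cite{Zh}]\label{thm:wall}
A closed simply connected oriented spin $6$--manifold with $H^3=0$ defines an element of $\SA(H^2)$ through the cup product and $p_1$. Every element of every $\SA(L)$ occurs. Any isomorphism between the data of two such manifolds is induced by an orientation preserving diffeomorphism.
\end{theorem}

\noindent For $c\in L^*$ set $\Phi(c)=(c^3,4c)\in\SA(L)$.

\begin{lemma}\label{lem:gen}
Let $\{\gamma_i\}$ be a basis of $L^*$. Then $\SA(L)$ is generated by the $\Phi(c)$ with $c$ of the form $\gamma_i$, $2\gamma_i$, $\gamma_j\pm\gamma_i$ or $\gamma_i+\gamma_j+\gamma_k$, where $i<j<k$.
\end{lemma}
\begin{proof}
Remove the coefficients $\mu_{ijk}$ using $\gamma_i+\gamma_j+\gamma_k$. The coefficients $\mu_{iij}$ and $\mu_{ijj}$ have the same parity, so they can be removed using $\gamma_j\pm\gamma_i$. Remove $\mu_{iii}$ using $\gamma_i$. What remains is $(0,p)$ with $24\,|\,p$, and $8\Phi(\gamma_i)-\Phi(2\gamma_i)=(0,24\gamma_i)$.
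\end{proof}

\subsection{Lattices and monodromy}
Lattices may be degenerate. The hyperbolic plane is denoted by $\Pi$. It has a basis $e,f$ with $e^2=f^2=0$ and $e\cdot f=1$.

\begin{lemma}[{\cite[Theorem I.2.9]{BHPV}}]\label{lem:witt}
An even lattice of rank $k$ embeds primitively in $\Pi^k$. Any two of its primitive embeddings in an even unimodular lattice containing $\Pi^{k+1}$ differ by an isometry.
\end{lemma}

\begin{theorem}[\cite{Eb,Be}]\label{thm:ebeling}
Consider a very ample linear system on $\CP^3$ or on its blow--up at a point. Suppose that some member has isolated singularities, one of them of type $x^3+y^3+z^4$. Let $\Lambda_0$ be the lattice of vanishing cycles of a smooth member. Then the monodromy group consists of all isometries of $\Lambda_0$ which act trivially on $\Lambda_0^*/\Lambda_0$ and preserve the orientation of the maximal positive subspaces.
\end{theorem}

\begin{theorem}[{\cite[Theorem B]{PS}}]\label{thm:ps}
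Let $\Sigma$ be the Milnor fibre of an isolated plane curve singularity, of genus at least $5$ and not of type $A$ or $D$, framed by the Hamiltonian vector field. A non--separating simple closed curve in $\Sigma$ is a vanishing cycle if and only if its winding number is zero. In particular these curves form one orbit of the geometric monodromy group.
\end{theorem}

\subsection{Cobordisms and open books}

\begin{theorem}[{\cite[Theorem 1.8]{La}}]\label{thm:lazarev}
Given two almost contactomorphic closed contact manifolds of dimension at least $5$, there are smoothly trivial Weinstein cobordisms from both of them to a common contact manifold.
\end{theorem}

\begin{theorem}[\cite{HH,BHH}]\label{thm:giroux}
Let $(M,\xi)$ be a closed contact manifold.
\begin{enumerate}
\item[a.] Any closed Legendrian submanifold $K$ lies in a page of a strongly Weinstein supporting open book, with its disk cotangent bundle as a Weinstein subdomain of the page.
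\item[b.] Any two strongly Weinstein supporting open books are related by positive stabilizations and destabilizations, conjugations and Weinstein homotopies.
\end{enumerate}
\end{theorem}

\noindent Strongly Weinstein means that all the pages are Weinstein, birth--death points being allowed. Part a.\ is the existence of partial open books \cite[Section 1.2]{BHH}, applied to the complement of a standard neighborhood of $K$.

\subsection{Notation.}
Coefficients are integral unless stated otherwise. Given a Weinstein domain $P$ and exact Lagrangian spheres $S_1,\ldots,S_N\subset P$, we write $|P;S_1,\ldots,S_N|$ for the total space of the corresponding Lefschetz fibration. It is obtained from $P\times\D^2$ by attaching Weinstein handles along Legendrian lifts of the $S_j$, placed over cyclically ordered points of $\partial\D^2$. See \cite[Section 6]{GP}. A \emph{$2$--handlebody} is a $6$--ball with $2$--handles attached.\\

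\noindent Throughout, $F\subset\CP^3$ is a smooth surface of large even degree $d$, with Fubini--Study form $\omega_0$ in the hyperplane class $H$. The lattice $\Lambda=H^2(F)=H_2(F)$ is even and unimodular, it contains $\Pi^k$ with $k=2\binom{d-1}{3}+1$, and $H$ is primitive.

\section{The fibre and its spheres.}\label{sec:fibre}

\subsection{Fibrations with dual disks}
A \emph{dual disk} for a Lagrangian sphere $S$ in a Weinstein domain $P$ is an embedded Lagrangian disk, with Legendrian boundary in $\partial P$, which meets $S$ transversely in one point. In dimension $4$ dual disks survive handle attachments, since their boundaries generically miss the attaching spheres. They also survive Weinstein homotopies, since these induce symplectomorphisms of the completions which preserve the Liouville form at infinity.

\begin{proposition}\label{prop:dual}
Let $V'$ be a Weinstein domain with $c_1=0$ which is diffeomorphic to a $2$--handlebody. Then $\partial V'$ has a filling $V=|P;S_1,\ldots,S_N|$, $N\geq1$, with these same two properties and such that each $S_j$ has a dual disk in $P$.
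\end{proposition}
\begin{proof}
The subcritical part $V_0$ of $V'$ is homotopic to a product $P_0\times\D^2$ \cite{CE}. Let $K\subset\partial V_0$ be the attaching link of the $3$--handles. The manifold $\partial V_0$ is simply connected and $H_2(\partial V_0)=H_2(V_0)$. Since $H_3(V')=0$ and $H_2(V')$ is free, the components of $K$ form a basis of a direct summand of this group.

Compare the open book $(P_0,\mathrm{id})$ with one given by Theorem \ref{thm:giroux}.a. Two stabilizations $(Q\cup h_1,\tau_1\phi)$ and $(Q\cup h_2,\phi\tau_2)$ of an open book $(Q,\phi)$ have the common stabilization $(Q\cup h_1\cup h_2,\tau_1\phi\tau_2)$. Hence, by Theorem \ref{thm:giroux}.b and induction, our two open books have a common iterated stabilization, up to conjugation and homotopy. We may take it non--trivial. Let $P$ be its page.

As a stabilization of $(P_0,\mathrm{id})$, this open book bounds a Lefschetz fibration with total space $V_0$ \cite{GP}. Each of its vanishing cycles has a dual disk, namely the cocore of the handle added with it. The components of $K$ lie in $P$ and have dual disks which extend cotangent fibres. Append them to the list of vanishing cycles and call the total space $V$. Its boundary is the Legendrian surgery along $K$, that is, $\partial V'$. By the first paragraph $V$ and $\partial V$ are simply connected, $H_3(V)=0$ and $H_2(V)$ is free. Thus $V$ is a $2$--handlebody by Smale's theorem. Finally $c_1(V)=0$ because $H^2(V)$ injects in $H^2(\partial V)$.
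\end{proof}

\subsection{Vanishing spheres}
Let $\SN$ be the set of polynomials $g$ of degree $d$ on $\C^3$ whose projective zero set has an ordinary double point at the origin and no other singularity. It is connected. For $g$ in a compact subset of $\SN$ and $\eta>0$ small, the closure $F_g$ of $\{g=\eta\}$ is smooth and contains a Lagrangian vanishing cycle $T_g$ close to the origin. Moser's argument along paths shows that the pairs $(F_g,T_g)$ are all symplectomorphic, and that loops in $\SN$ induce symplectomorphisms of the pair.

\begin{definition}
A Lagrangian sphere $T\subset(F,\omega_0)$ is a vanishing sphere if $(F,T)$ is symplectomorphic to $(F_g,T_g)$.
\end{definition}

\noindent If two Lagrangian spheres meet transversely in one point, then the product of their Dehn twists takes one to the other up to Hamiltonian isotopy \cite{Se}. So if one of them is a vanishing sphere, both are.

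\begin{proposition}\label{prop:embed}
Let $P$ be a connected Weinstein $4$--manifold with $c_1=0$, and let $S_1,\ldots,S_N\subset P$ be Lagrangian spheres with dual disks. For all large $d$, a rescaled copy of $P$ embeds symplectically in $F$ so that every $S_j$ is a vanishing sphere and $\Z H\oplus H_2(P)\longrightarrow\Lambda$ is a primitive embedding.
\end{proposition}
\begin{proof}
{\bf Linking the spheres.} Attach a handle along the boundary of each dual disk. This creates Lagrangian spheres $A_j$ meeting $S_j$ once. The cocores of the new handles are disjoint. Join them by bands through new $1$--handles to form a Lagrangian disk $D$ which meets each $A_j$ once. A last handle along $\partial D$ closes $D$ to a sphere $A_0$. All these $2$--handles are attached along boundaries of Lagrangian disks, so $c_1$ remains zero.

By \cite{AO,Pl} the resulting domain has the form $|\Sigma_0;\gamma_1,\ldots,\gamma_l,\gamma\,|$, where the curves are non--separating in the surface $\Sigma_0$ and $\gamma$ corresponds to the last handle. Append a second copy of $\gamma$. The matching sphere $B$ of the two copies is the union of the cocore of the first and the core of the second, so it meets $A_0$ once. It now suffices to embed $|\Sigma_0;\gamma_1,\ldots,\gamma_l,\gamma,\gamma\,|$ with $B$ a vanishing sphere.\\

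\noindent{\bf Embedding in a Milnor fibre.} A trivialization of the canonical bundle gives a framing of $\Sigma_0$ for which all the vanishing cycles have winding number zero. Let $\Sigma$ be the Milnor fibre of $x^k+y^{k+1}$, with $k$ large. Embed $\Sigma_0$ in $\Sigma$ with connected complement of large genus. The complement contains non--separating curves of every winding number, by the framed change of coordinates principle \cite[Section 2]{CS}. Sliding the bands of $\Sigma_0$ over such curves, we make the embedding preserve the framings.

Let $a_1,\ldots,a_\mu$ be a distinguished basis of vanishing cycles in $\Sigma$. Their Dehn twists generate the monodromy group. By Theorem \ref{thm:ps} we may assume that $\gamma=a_1$, and each $\gamma_i$ is the image of $a_1$ under a word in these twists. The Milnor fibre $\SM$ of $x^k+y^{k+1}+z^m$ is the Lefschetz fibration with fibre $\Sigma$ whose list of vanishing cycles consists of $m$ blocks $(a_1,\ldots,a_\mu)$.

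Deleting entries of a list gives a Weinstein subdomain. A Hurwitz move followed by a deletion replaces two consecutive entries $(a,c)$ or $(c,a)$ by the image of $c$ under $\tau_a$ or $\tau_a^{-1}$, and the two orders give the two signs. Thus each $\gamma_i$ can be extracted from finitely many consecutive blocks. Take the two copies of $\gamma$ to be the entries $a_1$ of two further consecutive blocks. For $m$ large this exhibits our domain as a Weinstein subdomain of $\SM$, up to homotopy. The sphere $B$ is one of the Thom--Sebastiani vanishing cycles of $\SM$. See \cite[Section 2]{Ke}.\\

\noindent{\bf Embedding in $F$.} Choose $m$ coprime to $k(k+1)$, so that $H_2(\SM)$ is unimodular. For large $d$, finite determinacy and Bertini's theorem give a surface of degree $d$ whose only singularity is of the type above. Its smoothing $F$ contains a rescaled copy of $\SM$. The vanishing cycles of $\SM$ come from nodal members of a Morsification, and so they are vanishing spheres in $F$.

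The lattice $H_2(\SM)$ is an orthogonal summand of $\Lambda$, and the primitive class $H$ lies in its complement. Also $H_2(P)$ is a direct summand of $H_2(\SM)$, since $\SM$ is obtained from $P$ by handles of index at most $2$. This gives the last assertion.
\end{proof}

\subsection{Lines and roots}
Let $\Gamma\subset\Lambda$ be a sublattice containing $H$. Suppose that $C\in\Gamma$ has product $1$ with some element of $\Gamma\cap H^\perp$, which we call a \emph{partner} of $C$. We say that $C$ is a \emph{line} of $\Gamma$ if $H\cdot C=1$ and $C^2=2-d$, and a \emph{root} of $\Gamma$ if $H\cdot C=0$ and $C^2=-2$.

\begin{lemma}\label{lem:spheres}
For $d$ large, every line of $\Lambda$ is represented by an embedded symplectic sphere in $(F,\omega_0)$, and every root by an embedded Lagrangian sphere. If $T$ is a vanishing sphere, the lines and roots of $T^\perp$ have such representatives disjoint from $T$.
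\end{lemma}
\begin{proof}
We prove the second statement. The first is proved in the same way, with no node imposed. For $g\in\SN$, the proper transform of $\{g=0\}$ in the blow--up of the origin runs over a Zariski open subset of the very ample system $|dH-2E|$. Its lattice of vanishing cycles is $\Lambda_0=\langle H,T\rangle^\perp$. For $d$ large Theorem \ref{thm:ebeling} applies, and the monodromy is realized by symplectomorphisms of $(F,T)$.

The lattice $\langle H,T\rangle$ is primitive in $\Lambda$, since $T$ meets another vanishing cycle once. If $C$ is a line or a root of $T^\perp$, its partner shows that $\langle H,T,C\rangle$ is primitive too. By Lemma \ref{lem:witt}, two classes $C,C'$ of the same kind are related by an isometry of $\Lambda$ fixing $H$ and $T$. It acts trivially on $\Lambda_0^*/\Lambda_0$. Composing if necessary with the reflection in a vector of square $2$ orthogonal to $H,T,C'$, we meet the orientation condition. Thus a symplectomorphism of $(F,T)$ takes $C$ to $C'$, and it is enough to represent one class of each kind.

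For a root, smooth a surface having a node at the origin and an $A_2$ singularity elsewhere. The latter gives a Lagrangian sphere disjoint from $T$ and a partner for it. For a line, choose $g\in\SN$ vanishing on three projective lines $\ell,\ell',\ell''$ which miss the origin, with $\ell$ meeting $\ell'$ but not $\ell''$. They persist as symplectic spheres in $F_g\setminus T_g$, and $\ell'-\ell''$ is a partner of $\ell$.
\end{proof}

\section{Chains and legs.}\label{sec:legs}

Fix sublattices $R\subset\Gamma\subset\Lambda$ with $H\in R$.

\begin{definition}
A chain in $\Gamma$ is a sequence $C_1,\ldots,C_n$ of lines and roots of $\Gamma$, with $n=\rk\Gamma$, together with forms $q\in R^*$ and $c_1,\ldots,c_n\in(R/\Z H)^*$, such that $H,C_1,\ldots,C_n$ generate $\Gamma$ and
\begin{equation}\label{eq:rel}
\sum_kC_k=dH,\qquad x=q(x)H-\sum_kc_k(x)C_k\quad\mbox{for all }x\in R .
\end{equation}
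The chain is positive for $u\in R\otimes\R$ if $c_1(u)<\ldots<c_n(u)$ and, for every root $C_k$, the number
$$A_k(u)=u\cdot C_k-\sum_{j<k}\big(c_k(u)-c_j(u)\big)\,C_j\cdot C_k$$
is positive.
\end{definition}

\noindent A chain has exactly $d^2$ lines, and $q(H)=1$. Represent its classes by spheres in $F$ as in Lemma \ref{lem:spheres}. They are allowed to intersect each other. Blow up the smooth manifold $\CP^3$ along $C_n$, then along the copy of $C_{n-1}$ in the proper transform of $F$, and so on. The normal bundles are sums of two complex line bundles, so this makes sense. Call the result $\widehat Z$, and denote the last proper transform again by $F$. Its normal bundle is trivial by (\ref{eq:rel}). The \emph{leg} $Z^\circ$ of the chain is the complement of an open tubular neighborhood of $F$ in $\widehat Z$.\\

\noindent We have $H^3(\widehat Z)=0$, and $H^2(\widehat Z)$ has a basis $H,E_1,\ldots,E_n$, with $E_k$ restricting to $C_k$ on $F$. The restriction to $F$ has image $\Gamma$ and kernel generated by $[F]=dH-\sum E_k$. A fibre of the last exceptional divisor meets $F$ once. This and the Gysin sequence give
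\begin{equation}\label{eq:homleg}
\pi_1(Z^\circ)=1,\qquad H^2(Z^\circ)=\Gamma,\qquad H^3(Z^\circ)=\Gamma^\perp,
\end{equation}
where the last two identifications are by restriction to $\partial Z^\circ=F\times\sS^1$.\\

\noindent An element $x\in R$ lifts to $\hat x=q(x)H-\sum c_k(x)E_k\in H^2(\widehat Z)$. In the blow--up along a curve $C$ whose normal bundle has degree $\nu$,
$$(x-cE)^3=x^3-3c^2\,x\cdot C+c^3\nu,\qquad p_1\,(x-cE)=p_1\,x-3\,x\cdot C+c\nu .$$
For $C_k$ we have $\nu=C_k^2+(dH-\sum_{j>k}C_j)\cdot C_k$. Writing $q,c_k$ for $q(x),c_k(x)$, we obtain
\begin{align}
\hat x^3&=q^3+\sum_kc_k^2\big((dc_k-3q)H\cdot C_k+c_kC_k^2\big)+\sum_{k<j}c_k^2(3c_j-c_k)\,C_k\cdot C_j,\label{eq:cubic}\\
p_1\hat x&=4q+\sum_k\big((dc_k-3q)H\cdot C_k+c_kC_k^2\big)+\sum_{k<j}(3c_j-c_k)\,C_k\cdot C_j.\label{eq:p1}
\end{align}
We call this pair of forms on $R$ the \emph{invariant} of the chain. In particular
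\begin{equation}\label{eq:Hterms}
H\hat x\hat x'=q(x)q(x')-\sum_{C_k\text{ line}}c_k(x)c_k(x'),\qquad p_1H=4-3d^2 .
\end{equation}

\noindent The main result of this section makes the legs symplectic.

\begin{theorem}\label{thm:leg}
Consider a chain which is positive for $u$, and a closed $2$--form $\eta$ on $F$ in the class $u$. For all small $\varepsilon>0$ the leg $Z^\circ$ has a symplectic form for which a collar of the boundary is the product of $(F,\omega_0+\varepsilon\eta)$ with an annulus.

Suppose moreover that $\Gamma=T^\perp$ for a vanishing sphere $T$, and that $\eta=0$ near $T$. Then $Z^\circ$ can be made to contain an embedded Lagrangian disk which meets the collar in the product of $T$ with a radial arc.
\end{theorem}

\noindent The leg is assembled from the following local model for the wall crossing in \cite{GS}.

\begin{lemma}\label{lem:wall}
Let $\omega$ be a symplectic form on $F$, $C\subset F$ a symplectic sphere, and $L_\pm$ Hermitian line bundles with $c_1(L_+)+c_1(L_-)=C$. For small $\delta>0$ there is a compact Hamiltonian $\sS^1$--manifold $N$ with moment image $[-\delta,\delta]$ such that:
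\begin{itemize}
\item[-] The boundary consists of the levels $\pm\delta$, which are the circle bundles of $L_\pm^{\pm1}$.
\item[-] Their reduced forms lie in the classes $[\omega]-\delta c_1(L_\pm)$ and tend to $\omega$ as $\delta\to0$.
\item[-] $N$ is diffeomorphic to the blow--up along $C$ of the disk bundle of $L_+$, minus a neighborhood of the proper transform of the zero section.
\end{itemize}
\end{lemma}
\begin{proof}
Choose a compatible almost complex structure on $F$ preserving $TC$, and unitary connections on $L_\pm$ with connection forms $\theta_\pm$ of period $1$. Let $\sigma$ be a section of $L_+\otimes L_-$ vanishing transversely exactly on $C$, with $\nabla\sigma$ complex linear along $C$. Then $|\bar\partial\sigma|\leq\mathrm{const}\cdot|\sigma|$. In the total space of $L_+\oplus L_-$ set
$$N=\big\{z_+z_-=\sigma,\ \ \big||z_+|^2-|z_-|^2\big|\leq1\big\},\qquad \Omega=\omega+\delta\,d\big(|z_+|^2\theta_++|z_-|^2\theta_-\big).$$
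In the splitting given by the connections, $\Omega$ is $\omega+O(\delta)$ on the horizontal part and $\delta$ times a standard form on the vertical part. For the corresponding split metric, the complex linear part of $\nabla(z_+z_--\sigma)$ has squared norm comparable to $\delta^{-1}(|z_+|^2+|z_-|^2)+|\partial\sigma|^2$, which is nowhere zero on $N$. The antilinear part has norm $O(|z_+z_-|)$. Their ratio tends to zero uniformly with $\delta$. Hence $N$ is symplectic for small $\delta$.

The action $(e^{it}z_+,e^{-it}z_-)$ has moment map $\delta(|z_+|^2-|z_-|^2)$. The levels $\pm\delta$ have one orbit over each point of $F$, and their reduced forms are $\omega$ plus $\delta$ times a fixed form in the class $-c_1(L_\pm)$. The projection to $z_+$ is the blow--down map in the last assertion.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:leg}.}
Set $a=H+\varepsilon u$, $s_k=\varepsilon c_k(u)$ and
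$$a(s)=a-\sum_k\max(s-s_k,0)\,C_k .$$
By (\ref{eq:rel}), $a(s)=a$ for $s\leq s_1$ and $a(s)=(q(a)-ds)H$ for $s\geq s_n$. Also $a(s_k)\cdot C_k=H\cdot C_k+\varepsilon A_k(u)$.

The class $(a(s_k)-H)/\varepsilon$ does not depend on $\varepsilon$. Represent it by a closed form $\eta_k$. If $C_k$ is a root, the integral of $\eta_k$ over $C_k$ is $A_k(u)>0$, and we add an exact form to make $\eta_k$ an area form on $C_k$. For small $\varepsilon$, the form $\omega_0+\varepsilon\eta_k$ is symplectic and $C_k$ is symplectic for it. Apply Lemma \ref{lem:wall} to this form, with
$$c_1(L_+)=\sum_{j\leq k}C_j,\qquad c_1(L_-)=-\sum_{j<k}C_j,\qquad\delta\ll\varepsilon .$$
Add $s_k$ to the moment map. We get a manifold $N_k$ whose boundary reduced forms are $O(\varepsilon)$--close to $\omega_0$ and lie in the classes $a(s_k\pm\delta)$.

Choose $s_0<s_1-\delta$ and $s_{n+1}>\max(0,s_n+\delta)$, both of size $O(\varepsilon)$. At these levels prescribe the forms $\omega_0+\varepsilon\eta$ and $(q(a)-ds_{n+1})\omega_0$. Over each interval of $[s_0,s_{n+1}]$ not covered by the $N_k$, let $\omega_s$ interpolate linearly between the forms at its ends. These forms are symplectic, being close to $\omega_0$. The class $-[\partial_s\omega_s]$ is the Euler class of the two adjacent boundary levels. So that circle bundle has a connection form $\theta$ with $d\theta=\partial_s\omega_s$, and $\omega_s+ds\wedge\theta$ is symplectic on its product with the interval.

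Consecutive pieces have isomorphic boundary circle bundles with equal reduced forms, and they glue by the coisotropic neighborhood theorem. At the level $s_{n+1}$ we glue the complement of a standard neighborhood of $F$ in $(\CP^3,q(a)\omega_{FS})$. Indeed the reduced forms of that neighborhood are $(q(a)-ds)\omega_0$, for small $s>0$. At the level $s_0$ the circle bundle is trivial and we add the product collar. The result is $Z^\circ$ by the last assertion of Lemma \ref{lem:wall}.\\

\noindent Suppose now that $\Gamma=T^\perp$. Take the spheres $C_k$ disjoint from $T$. Choose $\eta_k=0$ near $T$, and choose $L_\pm$, their connections and $\sigma$ trivial there. Then $T$ is Lagrangian in every reduced space and stays away from the fixed points. Use the embedding of $F$ in $\CP^3$ given by a symplectomorphism $(F,T)\cong(F_g,T_g)$. Then $T$ bounds a Lagrangian thimble, which meets $F$ only in $T$ and is nowhere tangent to $F$. Its intersections with the small levels of the standard neighborhood project to Lagrangian spheres that are $C^1$--close to $T$, and hence Lagrangian isotopic to $T$. Extend them to a smooth family of Lagrangian spheres $T_s$ in all the lower reduced spaces, equal to $T$ for $s\leq s_{n+1}$.

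Choose sections $\widetilde T_s$ of the circle bundles over $T_s$. They are isotropic, so the contraction of the symplectic form with $\partial_s\widetilde T_s$ is a closed $1$--form on a sphere, say $dh_s$. Rotating $\widetilde T_s$ pointwise by $h_s$, with the suitable sign, makes the union of the $\widetilde T_s$ Lagrangian. Such a lift is unique up to a rotation depending only on $s$. We can therefore make it agree with the thimble at one end and with $T$ times a radial arc at the other.\hfill$\Box$

\section{Construction of chains.}\label{sec:chains}

In this section $R=\Z H\oplus\Z v\oplus R_0$ is a primitive sublattice of $\Lambda$. We assume that $R_0\subset H^\perp$ and that $\rho=H\cdot v$ is coprime to $d$. We fix a primitive element $y\in R_0$, and take $d$ large in terms of $b=\rk R_0$. A chain is \emph{good} if it is positive for $v+\epsilon y$ for all small $\epsilon>0$, and if $q$ and the forms $c_k$ of its lines vanish on $R_0$.

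\begin{theorem}\label{thm:chains}
Let $\Gamma=\Lambda$, or $\Gamma=w^\perp$ with $w\in R^\perp$ and $w^2\neq0$. Let $q_0\in\Z$. For every sufficiently large odd integer $B$ there is a good chain in $\Gamma$ with
$$q(v)=q_0,\qquad\sum_{C_k\text{ line}}c_k(v)^2=B .$$
It can be chosen so that, for any $\Delta\in\SA(R/\Z H)$, there is another good chain in $\Gamma$ with the same $q$ and $c_k$, whose invariant differs by $\Delta$.
\end{theorem}

\noindent We first choose the forms $c_k$, then a provisional set of classes, and finally we correct the classes.

\subsection{Positions}
Write $(R/\Z H)^*=\Z\tau\oplus R_0^*$, where $\tau(v)=1$, $\tau(R_0)=0$ and the elements of $R_0^*$ vanish on $v$. Choose a basis $\gamma_1,\ldots,\gamma_b$ of $R_0^*$ with $\gamma_i(y)=i$. We refer to the forms $c_k$ as \emph{positions}, and to $\tau_k=c_k(v)$ as their \emph{levels}. The pairs $(c_k(v),c_k(y))$ will be distinct, and the positions are numbered in the lexicographic order of these pairs. Each position is labelled as a line or a root, and those labelled as lines are multiples of $\tau$.

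A sequence of integers $\alpha=(\alpha_k)$ is \emph{balanced} if $\sum\alpha_k=0$ and $\sum\alpha_kc_k=0$. For balanced $\alpha,\beta$ with disjoint supports define
$$\langle\alpha,\beta\rangle=\sum_{i<j}\alpha_i\beta_j\,\Phi(c_j-c_i)\in\SA(R/\Z H).$$
A \emph{line frame} is a pair of lines at consecutive levels. A \emph{root frame} is a set of roots whose positions are a translate of $\{0,\gamma_1,\ldots,\gamma_b\}$. A \emph{full frame} is a set of roots whose positions are a translate of $\{0,\tau,\gamma_1,\ldots,\gamma_b\}$.\\

\noindent Place the following finite patterns in pairwise disjoint intervals of levels, with the first pattern lowest.
\begin{enumerate}
\item[(1)] Three line frames. The two lines of the first one are called \emph{dependent}.
\item[(2)] At a single level, two root frames and $b$ further roots whose components in $R_0^*$ are $\gamma_1,\ldots,\gamma_b$. These $b$ roots are also called \emph{dependent}.
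\item[(3)] For each form $c$ listed below, two frames $I,J$ and two indices $i,j$, with $I<i<j<J$ and $c_j-c_i=c$:
\begin{enumerate}
\item[(a)] $c=\tau$ or $2\tau$, using lines and line frames;
\item[(b)] $c\in R_0^*$ one of the forms in Lemma \ref{lem:gen}, using roots and root frames at a single level;
\item[(c)] $c=\tau+\gamma_l$, $1\leq l\leq b$, using roots and full frames.
\end{enumerate}
There are unique balanced sequences $\alpha$, supported on $\{i\}\cup J$, and $\beta$, supported on $I\cup\{j\}$, with $\alpha_i=\beta_j=1$. They satisfy $\langle\alpha,\beta\rangle=\Phi(c)$.
\item[(4)] For each $l$, four roots with positions $g$, $g+\gamma_l$, $g+4\tau$, $g+4\tau+\gamma_l$, for some $g$, on which $\alpha=(-1,1,1,-1)$. We add lines at the three intermediate levels, on which $\beta=(1,-2,1)$. Expanding the cubes gives $\langle\alpha,\beta\rangle=(-6\tau^2\gamma_l,0)$.
\item[(5)] For each $l\leq l'$, four roots $g$, $g+\gamma_l$, $g+\tau$, $g+\tau+\gamma_l$, on which $\alpha=(-1,1,1,-1)$. We add four other roots at the same two levels, defined likewise with $\gamma_{l'}$, on which $\beta=(-1,1,1,-1)$. Then $\langle\alpha,\beta\rangle\equiv(6\tau\gamma_l\gamma_{l'},0)$ modulo $\SA(R_0)$.
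\end{enumerate}
The number of positions used so far depends only on $b$.

\begin{lemma}\label{lem:span}
Every element of $\SA(R/\Z H)$ is an integral combination of the elements $\langle\alpha,\beta\rangle$ above in which the patterns (3c) have coefficient $0$ or $1$.
\end{lemma}
\begin{proof}
Consider the linear form $\mu(v,v,\cdot)$ on $R_0$. Pattern (3c) changes it by $\gamma_l$ and pattern (4) by $-2\gamma_l$, so it can be made zero. Then $\mu(v,x,x)\equiv\mu(v,v,x)$ is even for $x\in R_0$. Pattern (5) changes $\mu(v,\cdot,\cdot)$ by $\gamma_l\otimes\gamma_{l'}+\gamma_{l'}\otimes\gamma_l$, so this form can be made zero on $R_0$. What remains lies in $\SA(\Z v)\oplus\SA(R_0)$, which is generated by (3a) and (3b) by Lemma \ref{lem:gen}.
\end{proof}

\noindent Above all the patterns, at distinct levels, add roots until there are $\rk\Gamma-d^2$ roots in total. These added roots are called \emph{filling}. Above them place one line, the \emph{top line}. Add lines at unused levels until there are $d^2-10$, with the sum of the levels of all the lines equal to $dq_0-\rho$. This number is odd, and hence so is the sum of the squares of these levels.

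Place the last ten lines at unused levels $\pm n_1,\ldots,\pm n_5$ so that the sum of the squares becomes $B$. This is possible for all large odd $B$. Indeed, a large integer $k$ has at least $\mathrm{const}\cdot k^{3/2}$ representations as a sum of five squares, and only $O(k^{5/4})$ of them have two equal squares or a square in a given finite set. Finally set $q(H)=1$, $q(v)=q_0$ and $q(R_0)=0$.

\subsection{Provisional classes}
Let $m-2=d^2+O(1)$ be the number of non--filling positions. The lattice $\Lambda$ contains about $d^3/3$ hyperbolic planes. So Lemma \ref{lem:witt}, applied to the saturation of $R+\Z w$, gives an orthogonal splitting
$$\Gamma=\Pi'\oplus\Pi^m\oplus\Gamma_1,\qquad R\subset\Gamma_1,\qquad\Pi'=\langle e',f'\rangle\cong\Pi .$$
Let $\langle e_0,f_0\rangle$ and $\langle e_1,f_1\rangle$ be the first two planes in $\Pi^m$. For $x\perp\langle e_0,f_0\rangle$, the class $x+ke_0+f_0$ has square $x^2+2k$ and partner $e_0$. If $H\cdot x$ is $0$ or $1$, it is a root or a line for exactly one $k$. Denote that class by $x^\sharp$.

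Complete $e_1-f_1$ to a basis of $\Pi^{m-1}$. The classes $x^\sharp$ of the added vectors, together with $e_0-f_0$, $e_1-f_1$ and $e_1-f_1+e_0$, form a basis of $\Pi^m$. It consists of roots, with partners provided by unimodularity. Assign them to filling positions.

Since $H\cdot R=\Z$, each element of a basis of $\Gamma_1/R$ has a lift $x$ with any prescribed value of $H\cdot x$. In this way the classes $x^\sharp$ give $d^2-4$ lines and all the remaining non--dependent roots. Assign them to non--dependent positions other than the top line. Let $\ell$ be one of these lines. Two non--dependent line positions are left, one of which is the top line. Assign to them, respectively,
$$\ell+e'\qquad\mbox{and}\qquad C_{\mathrm{top}}=\ell+z+ke'+f' .$$
Here $z\in(\Pi^m\oplus\Gamma_1)\cap H^\perp$ will be chosen shortly, and $k$ makes the square equal to $2-d$. Their partners are $f'$ and $e'$. The non--dependent classes now form a basis of $\Gamma/R$.\\

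\noindent The equations (\ref{eq:rel}) determine the $b+2$ dependent classes over $\Z$. The equations for $x\in R_0$ involve only root positions. They give the dependent roots, which lie in $(\Pi^m\oplus\Gamma_1)\cap H^\perp$ and do not depend on $z$. The equation for $v$ and $\sum C_k=dH$ then give the two dependent lines, as their levels are consecutive. Both have product $1$ with $H$, because there are $d^2$ line positions and their levels add up to $dq_0-\rho$. The classes $H,C_1,\ldots,C_n$ generate $\Gamma$. Only the squares and the partners of the dependent classes remain to be arranged.\\

\noindent At a root position, (\ref{eq:rel}) gives
$$A_k(v)=-\sum_{j>k}(\tau_j-\tau_k)\,C_j\cdot C_k .$$
The dependent lines precede all the roots. So $z$ enters only through the term $-(\tau_{\mathrm{top}}-\tau_k)\,z\cdot C_k$. The classes at root positions and $H$ are linearly independent in the non--degenerate lattice $\Pi^m\oplus\Gamma_1$. Hence some $z\perp H$ in this lattice has negative product with all of the former. Replacing $z$ by a large multiple, we make all these $A_k(v)$ as large as we wish.

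\subsection{Moves}
Let $\alpha,\beta$ be balanced sequences supported in one of the patterns. Apply Lemma \ref{lem:witt} to the saturated span of the projections of the non--filling classes to $\Pi^m$. It gives a hyperbolic plane $\langle e,f\rangle\subset\Pi^m$ orthogonal to all the non--filling classes. The \emph{move} $(\alpha,\beta)$ is the substitution
$$C_k\longmapsto C_k+\alpha_ke+\beta_kf .$$
The filling classes are unchanged, so moves can be repeated, each time with a new plane. Set $\bar\alpha(s)=\sum\alpha_j\max(s-\tau_j,0)$, and likewise $\bar\beta(s)$. These functions vanish outside the interval of levels of the pattern.

\begin{lemma}\label{lem:move}
A move preserves (\ref{eq:rel}), the lattice generated by the $C_k$, the products $H\cdot C_k$ and the existence of partners. It changes $C_k^2$ by $2\alpha_k\beta_k$, and $A_k(v)$ by $-\alpha_k\bar\beta(\tau_k)-\beta_k\bar\alpha(\tau_k)$. If the supports of $\alpha$ and $\beta$ are disjoint, it changes the invariant by $\langle\alpha,\beta\rangle$.
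\end{lemma}
\begin{proof}
The equations persist because $\alpha$ and $\beta$ are balanced. The span persists because $e$ and $f$ are combinations of filling classes. A partner of a non--filling class, projected to $\langle e,f\rangle^\perp$, is a partner of the new class. We have $A_k(v)=v_k\cdot C_k$, where $v_k=v-\sum_{j<k}(\tau_k-\tau_j)C_j$, and $v_k$ changes by $-\bar\alpha(\tau_k)e-\bar\beta(\tau_k)f$. This change is zero if $k$ is filling. If $k$ belongs to the pattern, $v_k$ is orthogonal to $e$ and $f$. The formula for $A_k(v)$ follows.

For disjoint supports, only the last sums in (\ref{eq:cubic}) and (\ref{eq:p1}) change. Together they read $\sum_{k<j}\psi(c_k,c_j)\,C_k\cdot C_j$, with
$$\psi(c,c')=\big(c^2(3c'-c),\,3c'-c\big).$$
Note that $\psi$ is affine in $c'$. The sequences $(e\cdot C_j)$ and $(f\cdot C_j)$ are balanced by (\ref{eq:rel}), and they are supported on the filling indices, which come after the pattern. So the products with filling classes contribute nothing to the change. The remaining change is $\sum_{k<j}(\alpha_k\beta_j+\beta_k\alpha_j)\psi(c_k,c_j)$. The sum of $\beta_k\alpha_j\psi(c_k,c_j)$ over all pairs vanishes, since $\alpha$ is balanced. Thus the change equals
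$$\sum_{i<j}\alpha_i\beta_j\big(\psi(c_i,c_j)-\psi(c_j,c_i)\big)=\sum_{i<j}\alpha_i\beta_j\,\Phi(c_j-c_i).\qedhere$$
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:chains}.}
Performing each move (3c) at most once changes the numbers $A_k(v)$ by an amount bounded in terms of the positions. Choose $z$ so that the $A_k(v)$ exceed this bound at all root positions.

Let $i$ be a dependent index, and let $I,J$ be the two frames of non--dependent positions in its pattern. Take balanced sequences $\alpha$, supported on $\{i\}\cup J$, and $\beta$, supported on $\{i\}\cup I$, with $\beta_i=1$. The integer $\alpha_i$ is arbitrary and $\Lambda$ is even, so the move can give $C_i$ the required square. It also gives $C_i$ the partner $e$, and it changes no other square. It does not change $A_k(v)$ at any root position: pattern (1) contains no roots, and in pattern (2) we have $\bar\alpha=\bar\beta=0$. Do this for every dependent index. The result is a chain. It is good, because the positions are ordered lexicographically and $A_k$ is linear.

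Given $\Delta$, write it as in Lemma \ref{lem:span} and perform the corresponding moves, with each $\alpha$ multiplied by its coefficient. The invariant changes by $\Delta$. Pattern (3a) contains no roots. In (3b) and (5) we have $\bar\alpha=\bar\beta=0$. In (4) we have $\bar\alpha=0$, and $\bar\beta$ vanishes at the levels of the roots. So only the moves (3c) affect the $A_k(v)$ of roots, and these numbers stay positive.\hfill$\Box$

\section{The sum of the legs.}\label{sec:end}

\subsection{Embedding a Weinstein handlebody}
The previous sections combine into the following statement.

\begin{theorem}\label{thm:host}
Let $V=|P;S_1,\ldots,S_N|$ be as in Proposition \ref{prop:dual}. Let $X=V\cup U$ be a closed manifold, with $U$ a $2$--handlebody. Then $X\#Y$ has a symplectic form whose restriction to $V$ is deformation equivalent to its Weinstein structure.
\end{theorem}

\begin{proof}
The manifold $X$ has only handles of even index, $H^2(X)=H^2(V)$, and $X$ is spin. Let $L=H^2(Y)\oplus H^2(X)$, with the forms of $X\#Y$.\\

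\noindent{\bf A basis of $L$.} Let $t_0$ and $y$ be the third and fourth basis vectors in (\ref{eq:Y}), and let $R_0=\Z y\oplus H^2(X)$. On the span of the first two, multiplication by $t_0$ defines the even form $Q=2(x_1^2+x_1x_2-x_2^2)$. It is preserved by $g(x_1,x_2)=(x_1+x_2,\,x_1+2x_2)$. Take a large multiple $k$ of $5$ and set
$$d=2(k^2+k-1),\qquad\rho=2k+1 .$$
These are coprime, since $\rho^2-2d=5$. For $l\geq0$, the vectors $a=-g^l(k,1)$ and $a'=-g^l(1,0)$ form a basis of $\Z^2$ with
$$Q(a,a)=d,\qquad Q(a,a')=\rho,\qquad Q(a',a')=2 .$$
The first coordinate $a_1$ of $a$ tends to $-\infty$ with $l$. We let $l$ run over the multiples of the order of $g$ modulo $d$, so that $a_1\equiv-k\bmod d$. Fix $r>\rk\Lambda$ with $r\equiv-6k^3\bmod3d$. Note that $6\,|\,r$. Define
$$t=t_0+\frac{d(4-d^2)}{24}\,y,\qquad h=a+\kappa t+\nu y,\qquad v=a'+\lambda t .$$
Here $\kappa=(r-6a_1^3)/3d$, and the integers $\nu$ and $\lambda$ are chosen to obtain the last two conditions in
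\begin{equation}\label{eq:target}
p_1t=d(4-d^2),\qquad h^3=r,\qquad p_1h=r(4-3d^2),\qquad0\leq h^2v<d .
\end{equation}
This is possible because $24$ divides both $d(4-d^2)$ and $r(4-3d^2)$, and $h^2t=d$. Then $L=\Z t\oplus\Z h\oplus\Z v\oplus R_0$. We have $t^2=0$, and the classes $t,h,v$ have zero product with $R_0$.

We claim that $hv^2\to-\infty$ as $l\to\infty$. The vector $a''=a'-(\rho/d)a$ is $Q$--orthogonal to $a$ and $Q(a'',a'')=-5/d$. Therefore
$$h\big(v-(\rho/d)h\big)^2=6a_1(a''_1)^2-5\kappa/d\longrightarrow-\infty .$$
The claim follows, since $h^2v$ and $h^3$ are bounded.\\

\noindent{\bf The lattice $R$.} Give $R=\Z h\oplus\Z v\oplus R_0$ the even form $x\cdot x'=txx'$. Its matrix in this basis does not depend on $l$. Extend the form to $R\oplus H_2(P)$ as follows. On $H_2(P)$ it is the intersection form, the classes $h,v,y$ are orthogonal to $H_2(P)$, and $H^2(X)$ pairs with $H_2(P)$ by restriction to $P\subset V$.

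Embed $P$ in $F$ by Proposition \ref{prop:embed}. The rank of $R\oplus H_2(P)$ does not depend on $d$. So for $d$ large Lemma \ref{lem:witt} gives a primitive embedding $R\oplus H_2(P)\subset\Lambda$ which extends that of $H_2(P)$ and sends $h$ to $H$. We are now in the setting of Section \ref{sec:chains}.

The spheres $S_j$ bound in $V$, so they are orthogonal to $R$. As $H_3(V)=0$ and $H_2(V)$ is free, they form a basis of a direct summand of $H_2(P)$. Complete them to a basis $w_1,\ldots,w_{r_0}$ of $R^\perp$, with $w_j=S_j$ for $j\leq N$. Adding multiples of $w_1$ to the new vectors, we may assume that all $w_i^2\neq0$. Set $\Gamma_i=w_i^\perp$ for $i\leq r_0$, and $\Gamma_i=\Lambda$ for $r_0<i\leq r$.\\

\noindent{\bf The smooth manifold.} Choose a good chain in each $\Gamma_i$, with leg $Z_i^\circ$. Let $\Sigma$ be a sphere with $r$ holes, and set
$$Z=(F\times\Sigma)\cup Z_1^\circ\cup\ldots\cup Z_r^\circ .$$
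By (\ref{eq:homleg}), $Z$ is simply connected and the Mayer--Vietoris sequence reads
$$0\to\Z\to H^2(Z)\to\Lambda\oplus\bigoplus\Gamma_i\to\Lambda^r\to H^3(Z)\to\Lambda^{r-1}\oplus\bigoplus\Gamma_i^\perp\to\Lambda^r .$$
The middle map has kernel $\bigcap\Gamma_i=R$. It is onto, because the $w_i$ form a basis of a primitive sublattice of the unimodular lattice $\Lambda$. The last map identifies $\Lambda^{r-1}$ with the tuples of sum zero, and it is injective because the $w_i$ are independent. Hence $H^3(Z)=0$, and $H^2(Z)$ is an extension of $R$ by $\Z[F]$.

Identify $L$ with $H^2(Z)$ by sending $t$ to $[F]$, and $x\in R$ to the class glued from the lifts $\hat x\in H^2(\widehat Z_i)$ and the pull--back of $x$ to $F\times\sS^2$. These classes extend over the standard cobordism between the fibre sum $Z$ and the disjoint union of $F\times\sS^2$ and the $\widehat Z_i$. So the cubic form and $p_1$ of $Z$ restrict on $R$ to the sum of the invariants of the chains. We also have $c_1(\widehat Z_i)=(4-d)H+[F]$, and the formula for the Chern class of a fibre sum gives
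\begin{equation}\label{eq:c1}
c_1(Z)=(4-d)h+(2-r)t .
\end{equation}
Since $d$ and $r$ are even, $Z$ is spin.\\

\noindent{\bf Matching the invariants.} The triple products containing $t$ agree in $Z$ and in $X\#Y$, by the definition of the form on $R$. So does $p_1t$, since three times the signature of $F$ is $d(4-d^2)$. By (\ref{eq:Hterms}), (\ref{eq:target}) and goodness, so do $h^3$, $p_1h$ and the triple products containing both $h$ and an element of $R_0$. The other two products containing $h$ are, in $Z$,
$$h^2v=\sum_iq_i(v),\qquad hv^2=\sum_i\big(q_i(v)^2-B_i\big),$$
where the odd number $B_i$ is the sum of the squares of the levels of the lines in the $i$--th chain.

Fix the first $r-1$ chains independently of $l$. For each $l$ there are unique integers $q_r(v)$ and $B_r$ for which these two products take their values in $X\#Y$. The first takes finitely many values and the second tends to $+\infty$ with $l$. Moreover $B_r$ is odd, because $h^2v\equiv hv^2\bmod2$ and $r$ is even. Fix $l$ large and take the last chain from Theorem \ref{thm:chains}.

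The difference between the forms of $X\#Y$ and those of $Z$ now vanishes whenever an argument is $t$ or $h$. It is thus an element of $\SA(R/\Z H)$. By the second part of Theorem \ref{thm:chains} we can change the last chain so that the difference is zero. Theorem \ref{thm:wall} gives a diffeomorphism $Z\cong X\#Y$ inducing our identification.\\

\noindent{\bf The symplectic form.} Choose $\epsilon>0$ such that all the chains are positive for $u=v+\epsilon y$. This class vanishes on $H_2(P)$, so it has a representative $\eta$ which vanishes near $P$. Give $F\times\Sigma$ the sum of $\omega_0+\varepsilon\eta$ and an area form of large total area. Extend it over the legs by Theorem \ref{thm:leg}, with $T=S_j$ in the $j$--th leg for $j\leq N$.

Take a large disk $\D^2\subset\Sigma$ and disjoint arcs, leaving it radially and in cyclic order, to the first $N$ holes. The product of $S_j$ with the $j$--th arc joins the Lagrangian disk in $Z_j^\circ$. We obtain $N$ disjoint Lagrangian disks attached to $P\times\D^2$ along the spheres $S_j$. Near the $j$--th arc, correct the product Liouville form by the differential of a cut--off primitive of its restriction to $S_j$. As $\D^2$ is large, this is a homotopy of Liouville structures. It makes the disks tangent to the Liouville field near their Legendrian boundaries. A thin neighborhood of the union of $P\times\D^2$ and the disks is then the Weinstein domain $|P;S_1,\ldots,S_N|$, up to deformation.

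The map $H_2(P)\to H_2(V)$ is onto. By the choice of the pairing between $R$ and $H_2(P)$, this embedding $V\to Z\cong X\#Y$ and the inclusion $V\subset X\#Y$ agree on $H_2$. They are therefore homotopic. By general position and $\pi_2(SO(4))=0$, homotopic orientation preserving embeddings of a $2$--handlebody in a simply connected $6$--manifold are isotopic. This proves the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}
If $\partial W$ is empty, remove a ball, use the standard contact sphere and fill it in at the end. So assume that $\partial W\neq\emptyset$.

Let $U$ be a $2$--handlebody in the interior of $W$ such that $H_2(U)\to H_2(W)$ is onto, and let $W_0$ be the closure of $W\setminus U$. The pair $(W_0,\partial U)$ is $2$--connected and $\partial U$ is simply connected. Hence $W_0$ is built on $\partial U$ with handles of index at least $3$, that is, on $\partial W$ with handles of index at most $3$. By Eliashberg's existence theorem \cite[Theorem 13.1]{CE}, $W_0$ is a Weinstein cobordism from $(\partial W,\xi)$ to some $(\partial U,\xi')$ with $c_1(\xi')=0$.

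The spin handlebody $U$, with its orientation reversed, has a Weinstein structure with $c_1=0$. Since $H^2(\partial U)$ is free, its contact boundary is in the almost contact class of $\xi'$. By Theorem \ref{thm:lazarev} we can add a smoothly trivial Weinstein cobordism to $W_0$ and assume that $\xi'$ is filled by a Weinstein $2$--handlebody with $c_1=0$. Let $V$ be the filling given by Proposition \ref{prop:dual}.

Apply Theorem \ref{thm:host} to $X=V\cup_{\partial U}U$ and remove the interior of $V$. This makes $U\#Y$ a cap for $(\partial U,\xi')$. After rescaling, glue it to $W_0$. The result is a cap for $(\partial W,\xi)$ diffeomorphic to $W\#Y$.\hfill$\Box$\\

\noindent{\bf Proof of Corollaries \ref{cor:common} and \ref{cor:closed}.}
Almost contact classes on a $5$--manifold correspond to $\mathrm{spin}^c$ structures, because $SO(5)/U(2)\cong\CP^3$. Those with $c_1=0$ come from spin structures. The spin bordism group vanishes in dimension $5$, and a spin null--bordism $W$ can be made simply connected by surgery. Theorem \ref{main} then gives Corollary \ref{cor:common}. The sphere $\sS^5$ has only one almost contact class, and there we take $W$ to be a ball. Gluing the resulting cap, suitably rescaled, proves Corollary \ref{cor:closed}.a. Part b.\ is the case $\partial W=\emptyset$.\hfill$\Box$

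\subsection{Dependence on the choices}
The smooth cap does not depend on $\xi$, but the symplectic form does, since the degree $d$ has to be large enough for $F$ to contain the page $P$. Every sufficiently large multiple $k$ of $5$ can be used in the proof of Theorem \ref{thm:host}, and (\ref{eq:c1}) gives
$$c_1^3=-(d-4)^2\big(r(d-4)+3d(r-2)\big).$$
This is unbounded. In particular, each manifold in Corollary \ref{cor:closed} carries infinitely many symplectic forms that are not deformation equivalent.

\end{document}
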